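\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,enumerate,algorithmic}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\tO}{\tilde{\mathcal{O}}}
\newcommand{\sO}{\mathcal{O}^*}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\tn}[1]{|#1|_{\mathbb{T}}}
\DeclareMathOperator{\diag}{diag}

\title{An Augmented Lagrangian Method for Basis Pursuit and\\ Sparse Linear Programs with Almost Quadratic Bit Complexity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a randomized algorithm that computes an $\epsilon$-feasible, $\epsilon$-optimal solution of a basis pursuit problem in $n$ variables in $n^{2+o(1)}\log^{\cO(1)}(1/\epsilon)$ bit operations, whenever the data and the solution are polynomially bounded and the measurement matrix has $n^{1+o(1)}$ nonzero entries or is a partial fast transform. No restricted isometry property, sparsity of the solution or bound on a condition number is assumed. The same bound holds for noisy recovery, and for all linear programs and box-constrained convex quadratic programs with such matrices. Up to a factor $n^{o(1)}$ and logarithms, this is the best known cost of solving a single sparse linear system. The previous bound for sparse linear programs with $\Theta(n)$ constraints was the cost $n^{\omega+o(1)}$ of multiplying dense matrices. Our algorithm uses no fast matrix multiplication. Its main ingredient is a data structure that, after $n^{2+o(1)}$ bit operations of preprocessing, solves each further system with a fixed sparse matrix in $n^{3/2+o(1)}$ bit operations. It is built from $2$-adic lifting, a sparse random projection and a fast lattice reduction algorithm.
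\end{abstract}

\section{Introduction}
This paper concerns the worst-case cost of solving the \emph{basis pursuit} problem
\begin{equation}\label{eq:bp}
\min_{x\in\R^n}\norm{x}_1\quad\text{subject to}\quad Ax=b
\end{equation}
to high accuracy, where $A\in\R^{m\times n}$ and $m\le n$. Problem \eqref{eq:bp} is the standard decoder in compressed sensing \cite{CRT,Don}. There $A$ is often a partial Fourier or cosine transform, so a product $Ax$ or $A^Ty$ costs $\cO(n\log n)$ operations, far less than a factorization. General sparse linear programs (LPs) have the same feature.

First-order methods exploit cheap products, but their worst-case cost is polynomial in $1/\epsilon$ or in a condition number. Interior point methods depend on $\log(1/\epsilon)$, but the fastest of them treat $A$ as a dense matrix. We show that both advantages can be had at once.

\subsection{Previous work on basis pursuit and sparse linear programs}
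Aybat and Iyengar \cite{AI} proved that their first-order augmented Lagrangian method FAL reaches accuracy $\epsilon$ in \eqref{eq:bp} after $\cO(n/\epsilon)$ products, with a constant that depends on the condition number of $A$ and the size of the solution. For a fast transform this is $\cO(n^2\log(n)/\epsilon)$ operations. In experiments with $m=n/4$ they saw the cost grow only like $\log(1/\epsilon)$. Linear rates for first-order methods are known under restricted strong convexity \cite{ANW}, and for general LPs in terms of a sharpness constant \cite{AHLL}, which can be exponentially bad. For matrix games of large dimension, the number of products needed is $\epsilon^{-2/3}$ up to logarithms \cite{KOS,WF}.

Cohen, Lee and Song \cite{CLS} solved LPs in essentially the time $n^{\omega}$ of matrix multiplication. See \cite{JSWZ,Song} for refinements and \cite{GPV23} for the bit complexity. A recent preprint \cite{OAI} gives $\omega\le 9/4$. For $m\ll n$ the bound $\tO(mn+m^{5/2})$ of \cite{BLL} is better. None of these bounds improves when $A$ is sparse.

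For one sparse linear system, conjugate gradients needs $\cO(n)$ products in exact arithmetic, but this count does not survive rounding. Peng and Vempala \cite{PV} were the first to go below $n^\omega$ bit operations, and Nie \cite{Nie} improved their bound. Kelner \cite{Kel} has now obtained $\tO(n\cdot\mathrm{nnz}(A)\log(\kappa/\epsilon))$ bit operations, where $\kappa$ is the condition number. Using this solver in each of the $\sqrt n$ steps of an interior point method gives $n^{5/2}$. Ghadiri, Peng and Vempala \cite{GPV21} used sparsity to speed up $p$-norm regression for $1<p<\infty$, and pointed to sparse LPs as a further target. Ghadiri \cite[\S3.2]{Gha} discusses the obstacles to solving sparse LPs faster than matrix multiplication. We know of no earlier bound below $n^\omega$ when $m=\Theta(n)$.

\subsection{New results}
We work with the box-constrained convex quadratic program
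\begin{equation}\label{eq:qp}
f_*=\min_{x\in[0,1]^n} f(x),\qquad f(x)=\tfrac12x^TQx+c^Tx,
\end{equation}
where $Q\in\Z^{n\times n}$ is symmetric positive semidefinite and $c\in\Z^n$. All entries are at most $2^L$ in absolute value, and $L\ge\max\{2,\log_2n\}$ is an integer. A \emph{product} is the exact multiplication of the matrix by an integer vector with $\cO(L)$-bit entries. We write
\[
\sO(t)=t\cdot2^{\cO(\sqrt{\log n})}L^{\cO(1)}.
\]

Our main result, Theorem~\ref{thm:main}, is that \emph{problem \eqref{eq:qp} can be solved to accuracy $2^{-L}$ with $\sO(n)$ products and $\sO(n^2)$ further bit operations}. Corollary~\ref{cor:lp} deduces the bit complexity $\sO(n\cdot\mathrm{nnz}(A))$ for LPs, and $\sO(n^2)$ for \eqref{eq:bp} with a fast transform. Thus the factor $1/\epsilon$ in the bound of \cite{AI} can be replaced by a power of $\log(1/\epsilon)$ on every instance, at the price of $n^{o(1)}$. For sparse LPs the exponent falls from $\omega$ to $2$. A linear system is a special case of \eqref{eq:qp}, so any smaller exponent would also improve on \cite{Kel}. Section~\ref{sec:noisy} covers noisy recovery.

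We call the algorithm LAL, for lattice-assisted augmented Lagrangian. The proof has three parts.
\begin{enumerate}[(i)]
\item Section~\ref{sec:conv} reduces each halving of the duality gap to $\cO(\sqrt n\log n)$ adaptively chosen linear systems with one matrix.
\item Section~\ref{sec:solver} is the core of the paper. It solves each of these systems in $\sO(n^{3/2})$ bit operations, after $\sO(n^2)$ preprocessing. So $\sqrt n$ successive systems cost about as much as one.
\item The preprocessing reduces a lattice basis of dimension $d\approx\sqrt n$ with entries of $B\approx\sqrt n$ bits. Appendix~\ref{sec:aux} does this in $d^{o(1)}\tO(d^2B^2)$ bit operations. The bound $d^{4+\varepsilon}B^{1+\varepsilon}$ of \cite{NS} would not suffice.
\end{enumerate}
The earlier ideas behind each part are credited where they are used.

\section{Preliminaries}\label{sec:prelim}
Logarithms are to base $2$, and $\norm\cdot$ is the Euclidean or spectral norm. The notation $\tO$ hides polylogarithmic factors. Inequalities, quotients, scalar functions and the product $\circ$ act on vectors entrywise. We use the following standard results. In each, the input numbers have $\cO(B)$ bits.
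\begin{enumerate}
\item[(P1)] Arithmetic, greatest common divisors and the following two tasks take $\tO(B)$ bit operations \cite{GG,WP}. (a) Recover a fraction with denominator at most $Z$ from an approximation with error less than $1/(2Z^2)$. (b) Recover a fraction with odd denominator at most $Z$, and numerator at most $Z'$ in absolute value, from its residue modulo $2^B>2ZZ'$.
\item[(P2)] Let $X$ be $d\times d$ with $d,\norm X,\norm{X^{-1}}\le2^{\cO(B)}$, and let $C$ be a constant. With $\cO(d^3)$ operations on $\cO(B)$-bit numbers one can compute $X^{-1}$ to within $2^{-CB}$. At the same cost one can compute an upper triangular dyadic matrix $TX$ with positive diagonal, where the singular values of $T$ are within $2^{-CB}$ of $1$. This is the backward stability of Householder QR \cite[Ch.~19]{Hig}.
\item[(P3)] A basis of a planar lattice can be Lagrange-reduced in $\tO(B)$ bit operations \cite{Sch91,Yap}. The first vector of the result is a shortest nonzero lattice vector. Its squared length is at most $2/\sqrt3$ times the determinant.
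\item[(P4)] If every nonzero vector of the dual of a lattice $\Lambda\subset\R^d$ has length at least $\delta$, then $\Lambda$ contains $d$ linearly independent vectors of length at most $d/\delta$ \cite{Ban}.
\end{enumerate}

Put $N=2n$. The primal-dual pairs of \eqref{eq:qp} form the affine set
\[
\cA=\big\{(u,v)\in\R^N\times\R^N:\ u=(x,\one-x),\ v=(Qx+c+y,\,y),\ x,y\in\R^n\big\}.
\]
We always store a pair through $(x,y)$, so rounding never takes us out of $\cA$. The gap $u^Tv=x^T(Qx+c)+\one^Ty$ is convex on $\cA$, and any two pairs satisfy
\begin{equation}\label{eq:mono}
(u-u')^T(v-v')=(x-x')^TQ(x-x')\ge0.
\end{equation}
If $u,v\ge0$ and $x'\in[0,1]^n$, then $f(x')-f(x)\ge v^T(u'-u)\ge-u^Tv$. Hence $f(x)\le f_*+u^Tv$.

A pair in $\cA$ is \emph{$\mu$-centered} if
\[
u,v>0,\qquad u_iv_i\ge\mu\ \text{ for all }i,\qquad u^Tv\le3\mu N.
\]
This is the usual wide neighborhood of the central path. In such a pair $u_i+u_{n+i}=1$, so $\min\{v_i,v_{n+i}\}\le3\mu N$. Also $|v_i-v_{n+i}|\le(n+1)2^L$. Therefore, if $|\log\mu|=\cO(L)$, all entries of a $\mu$-centered pair lie between $2^{-\cO(L)}$ and $2^{\cO(L)}$.

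\section{Convergence properties of LAL}\label{sec:conv}
LAL is displayed in Figure~\ref{alg:lal}. It runs in phases, and each phase turns a $\mu$-centered pair $(u^0,v^0)$ into a $(\mu/2)$-centered one. A phase is a relaxed alternating direction method \cite{EB} applied to a barrier problem, as in \cite{LMYZ}. Its multipliers grow geometrically, as in the exponential method of multipliers \cite{TB}. A few coordinates receive their own penalty parameters through low-rank updates, a device due to Karmarkar \cite{Kar}. Treating a small heavy part of the problem explicitly, to save queries to the rest, is also the strategy of \cite{KOS}.

\begin{figure}[t]
\hrule\smallskip
\textsc{Algorithm LAL}$(Q,c,L)$
\smallskip\hrule\smallskip
\begin{algorithmic}[1]
\STATE $\mu\gets2^{2L}$;\quad $(u^0,v^0)\gets$ the pair with $x=\frac12\one$, $y=4\mu\one$
\WHILE{$3\mu N>2^{-L}$}
\STATE pass to scaled coordinates;\quad $\theta\gets0\in\R^N$, $H\gets\emptyset$, $\tau\gets0$
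\WHILE{$\tau<10a(k+2)$}
\STATE $\bar u\gets\psi(\theta)$,\quad $\bar v\gets\psi(-\theta)$,\quad $p\gets\phi(\theta)$,\quad $q\gets\phi(-\theta)$
\STATE find $(u,v)\in\cA$ and $g$ that satisfy \eqref{eq:inexact}\label{ln:solve}
\STATE $E\gets\sum_ip_iq_ig_i^2$;\quad $\lambda\gets$ the largest power of $2$ with $\lambda\le\frac18$ and $\lambda E\le\frac{a^2}8$
\STATE $\theta\gets\theta+\lambda g$,\quad $\tau\gets\tau+\lambda$
\STATE for each $i\notin H$ with $|\theta_i|>\frac13$: add $i$ to $H$ and reset $\theta_i\gets0$\label{ln:reset}
\ENDWHILE
\STATE $(u^0,v^0)\gets\frac17(u^0,v^0)+\frac6{7\tau}\sum\lambda\,(u,v)$, summed over the inner iterations\label{ln:avg}
\STATE undo the scaling, round $(x,y)$ to $\cO(L)$ bits, and set $\mu\gets\mu/2$\label{ln:round}
\ENDWHILE
\RETURN the vector $x$ of $(u^0,v^0)$
\end{algorithmic}
\smallskip\hrule
\caption{The outer algorithm}\label{alg:lal}
\end{figure}

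A phase works in the scaled coordinates $(u/\alpha,\ \alpha\circ v/\mu)$, for which we keep the names $(u,v)$ and $\cA$. Scaling preserves \eqref{eq:mono} and the convexity of the gap. Each $\alpha_i$ is a power of $2$, chosen so that $u_i^0/v_i^0\in[\frac12,2]$ after scaling. Then $u_i^0v_i^0\ge1$ and $u_i^0+v_i^0\le\frac3{\sqrt2}(u_i^0v_i^0)^{1/2}$, so
\begin{equation}\label{eq:start}
u^0,v^0\ge0.7\cdot\one,\qquad (u^0)^Tv^0\le3N,\qquad\norm{u^0+v^0}_1\le4N.
\end{equation}

Let $a=\lceil2\sqrt N\rceil$, and let $k=\cO(\log N)$ be the least positive integer with $2^k-1>12a(k+2)$. Define
\[
\psi(t)=1+a\big((1+t/k)^k-1\big)\quad\text{and}\quad\psi(-t)=1/\psi(t)\quad(t\ge0),\qquad\phi=\max\{a,\psi\}.
\]
Note that $\phi(t)=a$ for $t\le\frac13$, because $\psi(\frac13)\le1+0.4a\le a$. So Line~\ref{ln:reset} ensures that $p_i=q_i=a$ for all $i\notin H$.

Line~\ref{ln:solve} inexactly minimizes, over $x\in\R^n$, the augmented Lagrangian
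\[
\frac{f(x)}\mu-\bar v^T(u-\bar u)+\frac12\sum_i\frac{q_i}{p_i}(u_i-\bar u_i)^2 .
\]
The exact minimizer gives a pair in $\cA$ of the form $u=\bar u+p\circ g$, $v=\bar v-q\circ g$. We require only that
\begin{equation}\label{eq:inexact}
u\ge\bar u+p\circ g-\tfrac1{100}\one,\qquad v\ge\bar v-q\circ g-\tfrac1{100}\one,\qquad
u^Tv\le(\bar u+p\circ g)^T(\bar v-q\circ g)+\tfrac N{10}.
\end{equation}

\begin{theorem}\label{thm:phase}
A phase that starts from a $\mu$-centered pair has $\cO(\sqrt n\log n)$ inner iterations. Throughout the phase, $|H|=\cO(\sqrt n\log n)$ and $\norm\theta_\infty<k+1$. The scaled pair computed in Line~\ref{ln:avg} is positive, its entrywise products are at least $0.51$, and its gap is at most $1.4N$.
\end{theorem}
\begin{proof}
We use the functions
\[
\xi(t)=\int_0^t\phi(r)\,dr,\qquad G(t)=\int_0^t\big(\phi(-r)\psi(r)-\phi(r)\psi(-r)\big)\,dr,
\]
whose properties are collected in Lemma~\ref{lem:scalar}. Sums without an index run over the inner iterations performed so far. Since $p_iq_i\ge a^2$, every step has $\lambda g_i^2\le\frac18$ and hence $|\lambda g_i|\le\frac18$. Each coordinate is reset at most once, from a value with $\frac13<|\theta_i|<\frac12$.

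By Lemma~\ref{lem:scalar}(ii), $\lambda p_ig_i\ge\xi(\theta_i+\lambda g_i)-\xi(\theta_i)-\frac16\lambda\bar u_i$. We sum this inequality and use \eqref{eq:inexact}. Applying $\xi(t)\ge-a|t|$ at the current value and at the reset gives
\begin{equation}\label{eq:lower}
\sum\lambda u_i\ \ge\ \frac56\sum\lambda\bar u_i-a\Big(\norm\theta_\infty+\frac12\Big)-\frac\tau{100}.
\end{equation}
Replacing $(\theta,g)$ by $(-\theta,-g)$ gives the same bound for $v_i$ and $\bar v_i$.

Next, $(\bar u+p\circ g)^T(\bar v-q\circ g)=N-\sum_iG'(\theta_i)g_i-E$. Lemma~\ref{lem:scalar}(iii) and $4\lambda\le\frac12$ therefore give
\[
\lambda u^Tv\le1.1N\lambda-\sum_i\big(G(\theta_i+\lambda g_i)-G(\theta_i)\big)-\tfrac12\lambda E.
\]
By Lemma~\ref{lem:scalar}(i), a reset lowers $G(\theta_i)$ by at least $a^2/18$. Summing, we obtain
\begin{equation}\label{eq:upper}
\sum\lambda u^Tv+\Psi\le1.1N\tau,\qquad\text{where }\Psi=\sum_iG(\theta_i)+\frac{a^2}{18}|H|+\frac12\sum\lambda E\ge0.
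\end{equation}
By \eqref{eq:mono} and \eqref{eq:start}, $u^Tv\ge u^Tv^0+v^Tu^0-3N$. Combining this with \eqref{eq:start}, \eqref{eq:lower} and \eqref{eq:upper} yields
\[
\Psi\le4.14N\tau+4Na\big(\norm\theta_\infty+\tfrac12\big).
\]
Suppose that $\norm\theta_\infty<k+1$ before an iteration. After it, $\norm\theta_\infty\le k+\frac32$ and $\tau\le10a(k+2)+\frac18$. Hence
\begin{equation}\label{eq:budget}
\Psi\le46Na(k+2)\le12a^3(k+2)<a^2(2^k-1).
\end{equation}
By Lemma~\ref{lem:scalar}(i), this forces $\norm\theta_\infty<k+1$ again. Thus \eqref{eq:budget} holds throughout, and $|H|=\cO(ak)$. There are $\cO(ak)$ iterations with $\lambda=\frac18$. Every other iteration has $\lambda E>a^2/16$, so \eqref{eq:budget} bounds their number by $\cO(ak)$ as well.

At the end of the phase $\tau\ge10a(k+2)$, and \eqref{eq:lower} gives $\frac1\tau\sum\lambda u_i\ge\frac5{6\tau}\sum\lambda\bar u_i-0.11$. Since $u_i^0\ge0.7$, the new value of $u_i^0$ is at least $\frac5{7\tau}\sum\lambda\bar u_i$. The same holds for $v_i^0$. As $\bar u_i\bar v_i=1$, the Cauchy--Schwarz inequality shows that their product is at least $25/49>0.51$. By convexity and \eqref{eq:upper}, the new gap is at most $(3+6.6)N/7\le1.4N$.
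\end{proof}

We now account for finite precision. An \emph{$L$-system} consists of a symmetric $K\in\Z^{n\times n}$ with $I\preceq K\preceq2^LI$ and a vector $r\in\Z^n$ with $\norm r_\infty\le2^L$. To \emph{solve} it is to find $x$ with $\norm{x-K^{-1}r}_\infty\le2^{-L}$.

\begin{corollary}\label{cor:reduce}
LAL returns $x\in[0,1]^n$ with $f(x)\le f_*+2^{-L}$ after $\cO(L)$ phases. For some $L'=\cO(L)$, a phase can be carried out by solving $\cO(\sqrt n\log n)$ $L'$-systems with one matrix, together with $\cO(\sqrt n\log n)$ products and $\sO(n^2)$ bit operations. This matrix is a multiple of $Q$ plus a known diagonal matrix.
\end{corollary}
\begin{proof}
The initial pair has $2\mu\le v_i\le6\mu$, so it is $\mu$-centered. By Theorem~\ref{thm:phase}, Line~\ref{ln:avg} gives a pair that is $(\mu/2)$-centered with a constant relative margin. Its unscaled entries are at least $2^{-\cO(L)}$, so it stays centered after the rounding in Line~\ref{ln:round}. The first claim now follows from $f(x)\le f_*+u^Tv$.

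In unscaled coordinates, the exact step in Line~\ref{ln:solve} is the pair in $\cA$ with $v+w\circ u=z$, where
\[
w_i=\frac{\mu q_i}{p_i\alpha_i^2},\qquad z_i=\frac\mu{\alpha_i}\Big(\bar v_i+\frac{q_i}{p_i}\bar u_i\Big).
\]
Split $w=(w',w'')$ and $z=(z',z'')$ into halves. The equations become
\begin{equation}\label{eq:newton}
\big(Q+\diag(w'+w'')\big)x=r:=z'-z''+w''-c,\qquad y=z''-w''\circ(\one-x).
\end{equation}
Since $\norm\theta_\infty<k+1$, all of $\alpha_i,\bar u_i,\bar v_i,p_i,q_i,w_i,z_i$ lie between $2^{-\cO(L)}$ and $2^{\cO(L)}$. The exact $x,y,u,v,g$ are therefore bounded by $2^{\cO(L)}$. So \eqref{eq:inexact} holds if $x$, $y$ and $g$ are computed to within $2^{-CL}$, for a suitable constant $C$. Also $\lambda\ge2^{-\cO(L)}$, so $\theta$ keeps $\cO(L)$ bits.

Let $K$ be the matrix of \eqref{eq:newton} when $p=q$. It is dyadic and fixed during the phase. The actual matrix is $K+D$, where $D$ is diagonal and supported on $S=\{i\le n:\ i\in H\text{ or }n+i\in H\}$. Thus
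\[
\big(I+(K^{-1})_{SS}D_{SS}\big)x_S=(K^{-1}r)_S,\qquad x=K^{-1}(r-Dx).
\]
The matrix on the left has inverse $I-((K+D)^{-1})_{SS}D_{SS}$, and both have norm $2^{\cO(L)}$. Hence all errors are amplified by at most $2^{\cO(L)}$. We need one system in $K$ for each new element of $S$, and two for each inner iteration. After rounding the right-hand sides and scaling by powers of $2$, these are $L'$-systems. By (P2), the dense systems of order $|S|$ cost $\cO(\sqrt n\log n)\cdot\sO(n^{3/2})=\sO(n^2)$ in total.
\end{proof}

\section{Solving the sub-problems}\label{sec:solver}
This section proves the following theorem. Its notation is independent of Section~\ref{sec:conv}.

\begin{theorem}\label{thm:solver}
Let $K\in\Z^{n\times n}$ be symmetric with $I\preceq K\preceq2^LI$, where $L\ge\max\{2,\log n\}$. There is a randomized preprocessing step that uses $\sO(n)$ products with $K$ and $\sO(n^2)$ bit operations, and succeeds with probability at least $1-2^{-L}$. If it succeeds, then every $L$-system with matrix $K$ can be solved deterministically with $\sO(\sqrt n)$ products and $\sO(n^{3/2})$ bit operations.
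\end{theorem}

Over a field, and with unit-cost arithmetic, such a trade-off follows from the block Krylov factorization of Eberly, Giesbrecht, Giorgi, Storjohann and Villard \cite{EGGSV}. Over the reals that method loses precision at every Krylov step. Our construction is an integer analogue of it. Digits take the place of Krylov steps, and a reduced lattice basis takes the place of the inverse of a block Hankel matrix.

The idea is as follows. Each product yields one $2$-adic digit of the exact solution. That solution normally has a denominator of about $n$ digits, so about $n$ products are needed to identify it. We perturb the right-hand side, by a relatively tiny amount, so that the denominator has only about $\sqrt n$ digits. Finding the perturbation is a closest vector problem in dimension about $\sqrt n$, and an exponentially poor approximation is good enough.

We fix the parameters
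\[
\beta=2^{4L},\qquad J=\beta K+I,\qquad M=2^{6L},\qquad s=2^{h^2},\qquad Z=2^{30\cdot11^hsL},\qquad 2^B=Z^{24},
\]
where $h$ is the least positive integer with $s\ge128L\sqrt n$. Then $2^{\cO(h)}=\sO(1)$, and both $s$ and $B$ are $\sO(\sqrt n)$. We have $\norm{J^{-1}}\le1$, and $\norm{Jx}_\infty\le M\norm x_\infty$ for all $x$. For an $L$-system,
\begin{equation}\label{eq:pert}
\norm{\beta J^{-1}r-K^{-1}r}\le\norm r/\beta\le2^{-2L}.
\end{equation}
Since $\det J$ is odd, $J^{-1}y$ has a well-defined residue modulo $2^B$ for every integer vector $y$.

\subsection{Lifting}
The next lemma is Dixon's lifting \cite{Dix}, for a matrix that is the identity modulo the base. We claim no novelty for it. Run to $\cO(n)$ digits and followed by (P1b), it solves one system within a bound of the kind proved by Kelner \cite{Kel}.

\begin{lemma}\label{lem:lift}
Given $y\in\Z^n$ modulo $2^B$, one can compute $J^{-1}y$ modulo $2^B$ with $\cO(B)$ products and $\tO(nB)$ bit operations.
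\end{lemma}
\begin{proof}
Write $y\equiv\sum_j\beta^jy_j$ with digit vectors $y_j\in\{0,\dots,\beta-1\}^n$. Put $e_0=0$ and
\[
z_j=(y_j+e_j)\bmod\beta,\qquad e_{j+1}=(y_j+e_j-z_j)/\beta-Kz_j.
\]
Then $Jz_j=y_j+e_j-\beta e_{j+1}$, so $J\sum_{j<l}\beta^jz_j\equiv y\pmod{\beta^l}$ for $l=B/(4L)$. The carries keep $\cO(L)$ bits, because $\norm{e_{j+1}}_\infty\le\norm{e_j}_\infty/\beta+2^{\cO(L)}$.
\end{proof}

\subsection{A sparse random projection}
Let $\rho=128L/s$. Let $U\in\Z^{n\times s}$ have independent entries, each equal to $0$ with probability $1-\rho$ and otherwise uniform on $\{0,\dots,2M-1\}$. Always $\norm U\le Z$. Define the lattice
\[
\Lambda=\{c\in\Z^s:\ J^{-1}Uc\in\Z^n\}.
\]

\begin{lemma}\label{lem:proj}
With probability at least $1-2^{-L}$, the matrix $U$ has at most $256Ln$ nonzero entries, and there is an odd positive integer $t\le Z$ such that the following hold.
\begin{enumerate}[(i)]
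\item $\Lambda$ contains $s$ linearly independent vectors of length at most $sZ^2$.
\item If $y\in\Z^n$ and $U^TJ^{-1}y\in\Z^s$, then $tJ^{-1}y\in\Z^n$.
\item For every $y\in\Z^n$ there is $c\in\Z^s$ with $\norm c\le Z^3$ and $J^{-1}(ty-Uc)\in\Z^n$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\Gamma=J^{-1}\Z^n/\Z^n$, a group of odd order. Write $\tn\cdot$ for the distance to the nearest integer. For $\chi\in\Gamma$, let $\sigma(\chi)$ be the number of indices with $\tn{\chi_i}\ge1/(2M)$. We use a union bound ordered by $\sigma$, as is done for low-density parity-check codes.

If $\tn{\chi_i}<1/M$ for all $i$, then $J$ maps the smallest representative of $\chi$ to an integer vector with entries less than $1$ in absolute value. Hence $\chi=0$. So an element of $\Gamma$ is determined by the indices counted by $\sigma$, together with the arc $[l/M,(l+1)/M)$ that contains each of these entries. It follows that at most $(nM)^j\le2^{7Lj}$ elements have $\sigma=j$, and that only $\chi=0$ has $\sigma=0$.

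Put $Y=2^s$. Call $\chi\ne0$ \emph{stable} if $\sigma(l\chi)\ge\sigma(\chi)/2$ for all $1\le l<Y$. Let $u$ be a column of $U$. If $\tn\vartheta\ge1/(2M)$, the average of $e^{2\pi\mathrm{i}l\vartheta}$ over $0\le l<2M$ has modulus at most $\frac12$. Therefore, for every $\chi$,
\[
\big|\mathbb E\,e^{2\pi\mathrm{i}u^T\chi}\big|\le(1-\rho/2)^{\sigma(\chi)}\le e^{-\rho\sigma(\chi)/2}.
\]
The Fej\'er kernel $\Phi(\vartheta)=Y^{-2}\sum_{0\le l,l'<Y}\cos(2\pi(l-l')\vartheta)$ is nonnegative, and it is at least $1-1/Y$ when $\tn\vartheta\le Y^{-2}$. So for stable $\chi$, with $\zeta=\rho\sigma(\chi)/8$,
\[
\mathbb P\big(\tn{u^T\chi}\le Y^{-2}\big)\le\mathbb E\,\Phi(u^T\chi)+\frac1Y\le e^{-2\zeta}+\frac2Y\le e^{-\zeta}.
\]
The last inequality holds because $16/s\le\zeta\le s/8$, which gives $e^{-\zeta}(1-e^{-\zeta})\ge8e^{-s/8}/s\ge2/Y$. The event holds for all $s$ columns with probability at most $e^{-16L\sigma(\chi)}$. Summing over $\chi$, we find that outside an event of probability $\sum_{j\ge1}2^{-9Lj}$,
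\begin{equation}\label{eq:good}
\text{no stable $\chi$ has }\max_i\tn{(U^T\chi)_i}\le Y^{-2}.
\end{equation}
By the Chernoff bound, $U$ has more than $256Ln$ nonzero entries with probability at most $e^{-128Ln/3}$. These two probabilities add up to less than $2^{-L}$. From now on assume \eqref{eq:good}.

Let $\chi\in\Gamma$ satisfy $\max_i\tn{(U^T\chi)_i}\le Z^{-2}$. A nonzero element that is not stable has a multiple, by a factor less than $Y$, whose $\sigma$ is less than half as large. Repeating this, we find $1\le l\le Y^{L+1}\le Z$ such that $l\chi$ is zero or stable. Since $lZ^{-2}\le Y^{-2}$, \eqref{eq:good} shows that $l\chi=0$. The entries of $U^T\chi$ are then multiples of $1/l$ within $Z^{-2}$ of integers, so they are integers. We have shown that
\begin{equation}\label{eq:kernel}
\max_i\tn{(U^T\chi)_i}\le Z^{-2}\quad\Longrightarrow\quad U^T\chi\in\Z^s\text{ and $\chi$ has order at most }Z.
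\end{equation}

Since $J$ is symmetric, the dual of $\Lambda$ is $\Z^s+U^TJ^{-1}\Z^n$. By \eqref{eq:kernel}, it has no nonzero vector of length at most $Z^{-2}$. So (P4) gives (i).

Let $t$ be the exponent of the subgroup $\{\chi\in\Gamma:U^T\chi\in\Z^s\}$. It is odd, and it is the order of some element, so $t\le Z$ by \eqref{eq:kernel}. This gives (ii).

The dual of the lattice $U\Z^s+J\Z^n$ is $\{\chi\in J^{-1}\Z^n:U^T\chi\in\Z^s\}$. By (ii), $ty$ has an integer inner product with each vector of this dual. Hence $ty\in U\Z^s+J\Z^n$, that is, $J^{-1}(ty-Uc)\in\Z^n$ for some $c\in\Z^s$. We may subtract any vector of $\Lambda$ from $c$. By (i) we can thus arrange $\norm c\le s^2Z^2\le Z^3$.
\end{proof}

\subsection{The data structure}
\begin{proof}[Proof of Theorem~\ref{thm:solver}]
\emph{Preprocessing.} Draw $U$, and assume the conclusions of Lemma~\ref{lem:proj}. The algorithm does not need to know $t$. Compute
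\[
F=U^TJ^{-1}U\bmod2^B
\]
by applying Lemma~\ref{lem:lift} to each column of $U$. This takes $\cO(sB)=\sO(n)$ products and $\sO(snB)=\sO(n^2)$ bit operations. The columns of
\[
\begin{pmatrix}2^BI&F\\0&Z^{11}I\end{pmatrix}
\quad\text{generate the lattice}\quad
\cL=\big\{(w,Z^{11}c):\ w,c\in\Z^s,\ w\equiv Fc\ (\mathrm{mod}\ 2^B)\big\}.
\]
Theorem~\ref{thm:lattice} computes a basis $V=(v_1,\dots,v_{2s})$ of $\cL$ whose dual basis $(v_i^*)$ satisfies
\begin{equation}\label{eq:reduced}
\norm{v_i}\,\norm{v_i^*}\le Z\qquad\text{for all }i.
\end{equation}
The cost is $\sO(s^2B^2)=\sO(n^2)$. We store $U$, $V$, and an approximation of $V^{-1}$ with error $2^{-3B}$, which (P2) provides at cost $\tO(s^3B)=\sO(n^2)$.

\emph{Step 1: a close lattice vector exists.} Given $r$, compute $f=Z^{11}U^TJ^{-1}r\bmod2^B$ by Lemma~\ref{lem:lift}, and put $\tau=(f,0)\in\Z^{2s}$. By Lemma~\ref{lem:proj}(iii) there is $c$ with $\norm c\le Z^3$ such that $z=J^{-1}(tZ^{11}r-Uc)$ is integral. Then $U^Tz\equiv tf-Fc\pmod{2^B}$. Hence
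\[
e=(U^Tz,\,-Z^{11}c)\qquad\text{satisfies}\qquad t\tau-e\in\cL.
\]
Since $t,\norm r,\norm U\le Z$, we have $\norm e\le Z^{15}$.

\emph{Step 2: finding one.} Write $\tau=\sum_i\alpha_iv_i$, and compute each $\alpha_i=\tau^Tv_i^*$ to within $Z^{-3}$. By Step 1 there are integers $m_i$ with
\[
t\alpha_i=m_i+e^Tv_i^*.
\]
Call $i$ \emph{long} if $\norm{v_i}\ge Z^{19}$. For long $i$, \eqref{eq:reduced} gives $|\alpha_i-m_i/t|\le Z^{-3}$, so (P1a) recovers the fraction $m_i/t$ in lowest terms. Let $t'$ be the least common multiple of the denominators found. It divides $t$. Put $m_i'=t'm_i/t$ for long $i$, and otherwise let $m_i'$ be an integer within $1$ of $t'\alpha_i$. Define $w',c'\in\Z^s$ by
\[
(w',\,-Z^{11}c')=t'\tau-\sum_im_i'v_i=\sum_i(t'\alpha_i-m_i')v_i.
\]
In the last sum a long index contributes at most $\norm e\norm{v_i^*}\norm{v_i}\le Z^{16}$, and any other index at most $Z^{19}$. Thus $\norm{w'}\le Z^{20}$ and $\norm{c'}\le Z^9$. The perturbed right-hand side is
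\[
y=t'Z^{11}r-Uc'.
\]
It satisfies $\norm y\le Z^{14}$ and, by the definition of $\cL$, $U^TJ^{-1}y\equiv w'\pmod{2^B}$.

\emph{Step 3: the denominator is small.} Let $c\in\Lambda$ have length at most $Z^3$. The number
\[
c^T(U^TJ^{-1}y-w')=(J^{-1}Uc)^Ty-c^Tw'
\]
is an integer, and it is divisible by $2^B=Z^{24}$. Its absolute value is at most $Z^{18}+Z^{23}$, so it is zero. By Lemma~\ref{lem:proj}(i), such vectors $c$ span $\R^s$. Hence $U^TJ^{-1}y=w'\in\Z^s$. By Lemma~\ref{lem:proj}(ii), $tJ^{-1}y$ is an integer vector, and its entries are at most $Z^{15}$ in absolute value.

\emph{Step 4: the solution.} Compute $J^{-1}y$ modulo $2^B$ by Lemma~\ref{lem:lift}. By Step 3 and (P1b), we can recover each entry of $J^{-1}y$ exactly. We have
\[
\Big\|\frac\beta{t'Z^{11}}J^{-1}y-\beta J^{-1}r\Big\|\le\frac{\beta\norm{Uc'}}{Z^{11}}\le\frac\beta Z\le2^{-2L}.
\]
By \eqref{eq:pert}, rounding $\beta J^{-1}y/(t'Z^{11})$ to multiples of $2^{-2L}$ solves the system.

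A query uses two liftings, one multiplication by each of $U$ and $U^T$, and $\cO(n+s^2)$ operations of type (P1) on $\cO(B)$-bit numbers. This is $\sO(\sqrt n)$ products and $\sO(n^{3/2})$ bit operations.
\end{proof}

\section{Complexity of LAL}\label{sec:main}
\begin{theorem}\label{thm:main}
With probability at least $1-2^{-L}$, LAL computes $x\in[0,1]^n$ with $f(x)\le f_*+2^{-L}$, using $\sO(n)$ products with $Q$ and $\sO(n^2)$ further bit operations.
\end{theorem}
\begin{proof}
In each phase of Corollary~\ref{cor:reduce}, apply Theorem~\ref{thm:solver} with parameter $L'$. A successful preprocessing step is valid for all right-hand sides, so they may be chosen adaptively. The $\cO(\sqrt n\log n)$ queries of a phase take $\sO(n)$ products and $\sO(n^2)$ bit operations. There are $\cO(L)$ phases. The probability of a failure is $\cO(L)2^{-L'}\le2^{-L}$ if $L'$ is a large enough multiple of $L$.
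\end{proof}

The final pair certifies its own accuracy, so a failure can be detected and the run repeated.

We say that a real matrix $A$ has \emph{size} $c_A$, where $n\le c_A\le n^{\cO(1)}$, if it is given as a product of $\cO(\log n)$ matrices with at most $c_A$ nonzero entries in total. A sparse matrix has size $\max\{n,\mathrm{nnz}(A)\}$. A partial Fourier, cosine or Hadamard matrix has size $\cO(n\log n)$. We assume that real data can be read to any requested number of bits.

\begin{corollary}\label{cor:lp}
Let $A\in\R^{m\times n}$ have size $c_A$, with $m=\cO(n)$. Let $W,\eta\ge2$ be integers, and let the entries of $b$, $c$ and the factors of $A$ be at most $W$ in absolute value. Let $0<\epsilon<1$ and $L=\lceil\log(nW\eta/\epsilon)\rceil$. Each of the following can be done in $\sO(n\,c_A)$ bit operations, with probability at least $1-2^{-L}$.
\begin{enumerate}[(i)]
\item If $\min\{c^Tx:Ax=b,\ x\ge0\}$ has an optimal solution $x_*$ with $\norm{x_*}_\infty\le\eta$, compute $x\ge0$ with $c^Tx\le c^Tx_*+\epsilon$ and $\norm{Ax-b}\le\epsilon$.
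\item If \eqref{eq:bp} has an optimal solution $x_*$ with $\norm{x_*}_\infty\le\eta$, compute $x$ with $\norm x_1\le\norm{x_*}_1+\epsilon$ and $\norm{Ax-b}\le\epsilon$.
\end{enumerate}
\end{corollary}
\begin{proof}
Let $\nu=\lceil(nW\eta+1)/\epsilon^2\rceil$ and $P(x)=c^Tx+\nu\norm{Ax-b}^2$. Round $b$, $c$ and the factors of $A$ to $L^{\cO(1)}$ bits, so that $P$ changes by at most $\epsilon/4$ on $[0,\eta]^n$. After rescaling, the rounded problem has the form \eqref{eq:qp} with parameter $L^{\cO(1)}$. An exact product with its matrix is computed factor by factor in $\sO(c_A)$ bit operations. So Theorem~\ref{thm:main} gives $x\in[0,\eta]^n$ with $P(x)\le P(x_*)+\epsilon=c^Tx_*+\epsilon$. This implies $c^Tx\le c^Tx_*+\epsilon$ and $\nu\norm{Ax-b}^2\le nW\eta+1$, which proves (i). For (ii), write $x=x^+-x^-$ and apply (i) to the matrix $A\,[\,I\ \ {-I}\,]$ with cost $\one$.
\end{proof}

In \cite{AI}, $\epsilon$-optimality is two-sided and $A$ has full row rank. In that case every $x$ satisfies $\norm x_1\ge\norm{x_*}_1-\sqrt n\norm{Ax-b}/\sigma_{\min}(A)$. The two-sided bound therefore follows on replacing $\epsilon$ by $\epsilon\min\{1,\sigma_{\min}(A)/\sqrt n\}$, which affects only $L$.

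\section{Extension of LAL to noisy recovery}\label{sec:noisy}
The bound $\sO(n\,c_A)$ also holds for the usual noisy formulations. Here $\eta$ bounds the $\ell_1$-norm of an optimal solution, and the parameters $\bar\lambda$ and $\delta$ below lie in $[0,W]$.

The penalized problem $\min_x\bar\lambda\norm x_1+\norm{Ax-b}^2$ is a convex quadratic program in $(x^+,x^-)\in[0,\eta]^{2n}$. Theorem~\ref{thm:main} applies to it after the rounding used above. The constrained problem
\[
\min\{\norm x_1:\ \norm{Ax-b}_\gamma\le\delta\}
\]
is an LP with $\cO(n)$ variables when $\gamma\in\{1,\infty\}$, so Corollary~\ref{cor:lp} applies.

For $\gamma=2$, let $t_*$ be the optimal value. Given $t\in[0,\eta]$, minimize
\[
\norm{A(x^+-x^-)-b}^2+(1+\delta^2/\epsilon^2)\big(\one^T(x^++x^-)-t\big)^2
\]
over $[0,\eta]^{2n}$ to accuracy $\epsilon^2/3$, and evaluate the result to the same accuracy. Accept $t$ if the computed value is at most $\delta^2+2\epsilon^2/3$. Every $t\ge t_*$ is accepted, because the minimum is then at most $\delta^2$. An accepted $t$ yields $x$ with $\norm{Ax-b}\le\delta+\epsilon$ and $\norm x_1\le t+\epsilon$. Bisection finds an accepted $t\le t_*+\epsilon$ in $\cO(L)$ steps.

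\section{Conclusion}
Basis pursuit, its noisy variants and general LPs can be solved to high accuracy with $n^{1+o(1)}$ matrix-vector products and $n^{2+o(1)}$ further bit operations, up to powers of $L$. In terms of known bounds, sparse linear programming is therefore no harder than solving one sparse linear system.

The result is asymptotic. The constants are large, we have not optimized the exponent of $L$, and we do not propose LAL as a practical replacement for FAL. Three questions remain open here: whether randomness can be removed, whether the dependence on $L$ can be made nearly quadratic, and whether $n\,c_A$ can be replaced by $m\,c_A$ when $m\ll n$.

\appendix
\section{Auxiliary results}\label{sec:aux}

\begin{lemma}\label{lem:scalar}
The functions of Section~\ref{sec:conv} satisfy the following, for all $t\in\R$ and $|\Delta|\le\frac18$.
\begin{enumerate}[(i)]
\item $\xi(t)\ge-a|t|$ and $G(t)\ge a^2t^2/2$. If $|t|\ge k+1$, then $G(t)\ge a^2(2^k-1)$.
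\item $\xi(t+\Delta)\le\xi(t)+\phi(t)\Delta+\frac43\psi(t)\Delta^2$.
\item $G(t+\Delta)\le G(t)+G'(t)\Delta+4\phi(t)\phi(-t)\Delta^2$.
\end{enumerate}
\end{lemma}
\begin{proof}
We have $\xi(t)=at$ for $t\le0$ and $\xi(t)\ge0$ for $t\ge0$. The function $G$ is even. On $[0,\infty)$,
\[
G'=a\psi-\max\{a/\psi,1\}\ge a(\psi-1),\qquad0\le\psi'\le\psi-1+a\le2\phi.
\]
Since $\psi(t)-1\ge at$ there and $\psi(k)-1=a(2^k-1)$, part (i) follows.

The functions $\phi$ and $G'$ are locally Lipschitz, so for (ii) and (iii) it suffices to bound their derivatives almost everywhere. Suppose that $|r-t|\le\frac18$ and $\phi'(r)\ne0$. Then $r\ge\frac13$ and $\phi(r)=\psi(r)$, and $\psi'\le2\psi(r)$ on $[0,r]$. So $\psi(t)\ge\frac34\psi(r)$ and $\phi'(r)\le2\psi(r)\le\frac83\psi(t)$. This gives (ii).

On $[0,\infty)$ we have $G''\le2a\psi'\le4a\phi$, and $\ln\phi$ is $2$-Lipschitz. So for $|r-t|\le\frac18$,
\[
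G''(r)\le4a\phi(|r|)\le4e^{1/4}a\phi(|t|)\le8\phi(t)\phi(-t).
\]
This gives (iii).
\end{proof}

The last result is the lattice reduction used in Section~\ref{sec:solver}. Its target is a form of Sch\"onhage's semi-reduction \cite{Sch84}. Recursion on overlapping segments, with the work charged to partial determinants, comes from Koy and Schnorr \cite{KS,Schn}; see also \cite{NS}. Low-precision recursive algorithms with heuristic analyses are given in \cite{KEF,RH}. We need a proved bound that controls every basis vector, and we obtain it by sweeping in both directions.

Call an upper triangular matrix with positive diagonal \emph{size-reduced} if $|r_{ij}|\le r_{ii}$ for all $i<j$.

\begin{theorem}\label{thm:lattice}
Let $h\ge1$, $s=2^{h^2}$, $d=2s$ and $B\ge d$. Let $R_0\in\Z^{d\times d}$ be size-reduced, with diagonal entries at most $2^B$. In $2^{\cO(h)}\tO(d^2B^2)$ bit operations one can compute a basis $V$ of $R_0\Z^d$ such that $\norm V,\norm{V^{-1}}\le2^{\cO(B)}$ and
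\[
\norm{v_i}\,\norm{v_i^*}\le2^{30\cdot11^hs}\qquad\text{for all }i,
\]
where $v_i$ is the $i$-th column of $V$ and $v_i^*$ is the $i$-th row of $V^{-1}$.
\end{theorem}
\begin{proof}
The \emph{profile} of a basis is the sequence $\ell_i=\log\mathrm{dist}(v_i,\mathrm{span}(v_1,\dots,v_{i-1}))$. For a triangular basis it is the logarithm of the diagonal. The \emph{drop} on an interval of indices is the maximum of $\ell_i-\ell_j$ over $i\le j$ in the interval. Put
\[
P_i=\ell_1+\dots+\ell_i,\qquad g=2^h,\qquad\gamma_q=10(11g)^q,\qquad\varepsilon=1/(2hd^2B).
\]

\emph{The algorithm.} A call of level $q$ receives a size-reduced dyadic matrix $R$ of order $2g^q$, and returns a unimodular matrix $W$.

A call of level $0$ returns $I$ if the drop of $R$ is at most $10$. Otherwise it Lagrange-reduces $R$ by (P3), and we say that it is \emph{active}.

A call of level $q\ge1$ splits its indices into $2g$ segments of length $g^{q-1}$, and starts with $W=I$ and $\hat R=R$. \emph{Step $j$} consists of the following operations.
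\begin{enumerate}[(a)]
\item Make a call of level $q-1$ on the diagonal block of $\hat R$ formed by segments $j$ and $j+1$. With its result $W'$, set $W\gets W\diag(I,W',I)$.
\item Use (P2) to compute a triangular $\hat R=TRW$, where $T$ has singular values in $[2^{-\varepsilon},2^{\varepsilon}]$.
\item Size-reduce $\hat R$ by subtracting integer multiples of earlier columns from later ones, and apply the same operations to $W$.
\end{enumerate}
A \emph{round} consists of a downward sweep, with steps $2g-1,\dots,1$, followed by an upward sweep, with steps $1,\dots,2g-1$. The call returns $W$ after the first round that ends with the drop of $\hat R$ at most $\gamma_q$. We make one call of level $h$ on $R_0$, and output $V=R_0W$.

\emph{Rounding errors.} For the analysis, imagine that every column operation is applied at once to the full basis, which starts as $R_0$. Below, $\ell_i$ and $P_i$ refer to this basis. A map $T$ as in (b) changes the distance from any vector to any subspace by a factor in $[2^{-\varepsilon},2^\varepsilon]$. Passing to a diagonal block of a triangular matrix is an orthogonal projection away from the earlier columns. By induction on the depth, the profile seen by any call is therefore within $h\varepsilon$ of the true one.

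Only active calls change the profile. Suppose that an active call sees the values $\ell>\ell'+10$. By (P3), the new first value lies in $[\ell',\ell-4]$. The sum is preserved, so both new values lie in $[\ell',\ell]$. In the true profile, one $P_i$ falls by at least $3$ and the others are unchanged. The two new true values lie within $2h\varepsilon$ of the interval between the old ones.

Initially $P_i\le dB$. Always $P_i\ge0$, because $4^{P_i}$ is an integer Gram determinant. So there are at most $d^2B$ active calls in all. Since $2h\varepsilon d^2B=1$, we obtain three facts.
\begin{itemize}
\item No $P_i$ ever increases, and always $-1\le\ell_i\le B+1$.
\item A call lowers the minimum of $\ell_i$ over its interval by at most $1$.
\item When a call of level $q$ returns, the drop on its interval is at most $\gamma_q+1$.
\end{itemize}

\emph{Every round but the last makes progress.} Consider a round of level $q$, and put $l=g^{q-1}$ and $\delta=\gamma_{q-1}+1$. Suppose that no $P_i$ at a segment boundary falls by more than $l\delta$ during the round. We show that this round is the last of its call. Let $\mu_j$ be the mean of the profile on segment $j$ at the start of the round. That mean stays within $\delta$ of $\mu_j$ throughout.

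After downward step $j$, the drop on segments $j$ and $j+1$ is at most $\delta$. Hence
\begin{equation}\label{eq:down}
\text{all values on segment $j+1$ are at least }\mu_j-2\delta.
\end{equation}
These values do not change again until upward step $j$.

Let $m_j$ be the maximum on segment $j$ after upward step $j$. That segment does not change again in the round. At this moment all values on segment $j+1$ are at least $m_j-\delta$, so $\mu_{j+1}\ge m_j-2\delta$. If there is a segment $j+2$, then by \eqref{eq:down} its values are at least $\mu_{j+1}-2\delta\ge m_j-4\delta$. Upward step $j+1$ lowers the minimum over these two segments by at most $1$. So at the end of the round, all values on segment $j+1$ are at least $m_j-5\delta$.

Each single segment ends with drop at most $\delta$. The drop on the whole interval is therefore at most $5\delta(2g-1)$. The drop of $\hat R$ is then at most $10g\delta\le11g\gamma_{q-1}=\gamma_q$, and the call returns.

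\emph{The number of calls.} At level $q$ all segment boundaries are multiples of $l$. A round that is not the last of its call thus lowers one of the $d/l$ numbers $P_l,P_{2l},\dots$ by more than $l\delta\ge l^2$. So the whole computation has at most $d^2B/l^3$ such rounds at level $q$. Let $N_q$ be the number of calls of level $q$. Then $N_{q-1}\le4g(N_q+d^2B/l^3)$, and since $g\ge2$,
\[
N_{q-1}g^{3(q-1)}\le N_qg^{3q}+4gd^2B.
\]
As $N_hg^{3h}=s^3\le d^2B$, we get $N_qg^{3q}\le5hgd^2B$ for all $q$.

\emph{The cost.} Every input $R$, and every $\hat R$ after (c), is size-reduced with diagonal in $[2^{-2},2^{B+2}]$. Since $B\ge d$, these matrices and their inverses have norm $2^{\cO(B)}$. The same then holds for $W=R^{-1}T^{-1}\hat R$ and its inverse, with a constant that does not depend on the level. It also holds for the result of a call of level $0$. So (P2) applies in (b), and all numbers, including the multipliers in (c), have $\cO(B)$ bits. Apart from its recursive call, a step of level $q$ takes $\cO(g^{3q})$ operations, and there are $N_{q-1}$ such steps. Together with the calls of level $0$, this is $\cO(h^2g^4d^2B)$ operations, each of cost $\tO(B)$.

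\emph{The output.} Write the final $\hat R=TV$ as $\diag(r_{ii})\,S$. Here $S$ is unit upper triangular with entries at most $1$ in absolute value, so the entries of $S^{-1}$ are at most $2^d$ in absolute value. The drop of $\hat R$ is at most $\gamma_h$. Hence column $i$ of $\hat R$ has length at most $\sqrt d\,2^{\gamma_h}r_{ii}$, and row $i$ of $\hat R^{-1}$ has length at most $\sqrt d\,2^{d+\gamma_h}/r_{ii}$. Therefore
\[
\norm{v_i}\,\norm{v_i^*}\le d\,2^{d+2\gamma_h+2\varepsilon}\le2^{3\gamma_h}=2^{30\cdot11^hs}.\qedhere
\]
\end{proof}

\end{document}
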